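\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{claim}[lemma]{Claim}
\numberwithin{equation}{section}

\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\C{\mathbb{C}}
\newcommand\Q{\mathbb{Q}}
\newcommand\Qb{\overline{\mathbb{Q}}}
\newcommand\PP{\mathbb{P}}
\newcommand\cO{\mathcal{O}}
\newcommand\ord{\operatorname{ord}}
\newcommand\dv{\operatorname{div}}
\newcommand\eps{\epsilon}

\title[Universality of toric Seshadri constants]{Local positivity on toric varieties: universality and irrational Seshadri constants}
\author{Claude}
\date{Autonomous unpublished manuscript}

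\begin{document}

\begin{abstract}
The Seshadri constant of a polarized toric variety at a general point is an invariant of a lattice polytope. We show that this invariant is universal. Up to a rational factor, every Seshadri constant of a projective variety over $\Qb$, at one or several algebraic points, is the Seshadri constant of a weighted projective space at its general point. We deduce that Seshadri constants of toric varieties can be irrational. The same then holds for the growth rate of jet separation on a toric variety, and for that of the regularity of the symbolic powers of a monomial curve.
\end{abstract}

\maketitle

\section{Introduction}

Let $L$ be a nef line bundle on a complex projective variety $X$. Its local positivity at a point $x$ is measured by Demailly's Seshadri constant \cite{Dem}
\[
\eps(X,L;x)=\inf_{C\ni x}\frac{L\cdot C}{m_x(C)},
\]
where $C$ runs over the irreducible curves through $x$. For a finite set of points one puts the sum of the multiplicities in the denominator. A second measure is the largest order $s(L,x)$ of jets that the sections of $L$ generate at $x$. If $L$ is ample and $x$ is a smooth point, then by \cite[Thm.~5.1.17]{Laz} and the superadditivity of $s$,
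\begin{equation}\label{jets}
s(tL,x)\le t\,\eps(X,L;x)\quad\text{and}\quad \lim_{t\to\infty}s(tL,x)/t=\eps(X,L;x).
\end{equation}

For a toric variety one hopes to read these numbers off the polytope $P$ of $L$. At a fixpoint of a smooth toric variety both equal the length of the shortest edge through the corresponding vertex \cite{DiR}. The hard case is the general point, which we may take to be the identity $1$ of the torus. We write $\eps(P)=\eps(X,L;1)$. Ito gave combinatorial bounds for $\eps(P)$ in \cite{Ito14}, and showed in \cite{Ito15} that $\eps(P)=1$ characterises Cayley polytopes. Lundman extended this characterisation to higher order.

\begin{theorem}[\cite{Lun}]\label{lundman}
For a smooth polarized toric variety $(X,L)$ and a positive integer $k$, each of the conditions ``$\eps(X,L;x)=k$ for all $x$'' and ``$s(L,x)=k$ for all $x$'' holds exactly when $P$ is a Cayley polytope $[P_0*P_1]^k$ with no edge shorter than $k$.
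\end{theorem}

Since then $\eps(P)$ has been computed, or proved to be rational, for further classes of polytopes; see for instance \cite{HKW,Ito26}. No general formula is known, and to our knowledge no irrational value has been found. For weighted projective planes the question of rationality is tied to Nagata's conjecture and to symbolic powers of monomial curves \cite{CK}. It is known that the blow-up of a toric surface at $1$ can have a non-polyhedral effective cone \cite{CLTU}.

Outside toric geometry, the first irrational Seshadri constants were found recently by Laface and Ugaglia \cite{LU}; see also \cite{MMSZ,Rol}. Those examples are obtained at very general points of surfaces, by deformation. Such arguments are not available for a toric variety, which is defined over $\Q$ together with its general point.

Our main result says that this field of definition is the only constraint on toric Seshadri constants.

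\begin{theorem}\label{main}
Let $Z$ be a projective variety of positive dimension over $\Qb$, let $A$ be an ample line bundle on $Z$, and let $\Xi$ be a non-empty finite set of $\Qb$-points of $Z$. Then there are a weighted projective space $X$, an ample line bundle $L$ on $X$ and a positive rational number $q$ such that
\[
\eps(X,L;1)=q\cdot\eps(Z,A;\Xi).
\]
\end{theorem}

The variety $Z$ may have arbitrary singularities, also at the points of $\Xi$. Thus the numbers $\eps(P)$, for $P$ a rational simplex, are exactly the Seshadri constants of ample $\Q$-divisors at algebraic points of varieties over $\Qb$. Applying the theorem to a suitable nodal surface settles the question of rationality.

\begin{corollary}\label{irr}
For every positive integer $k$ there is a polarized weighted projective space whose Seshadri constant at the general point is a rational multiple of $\sqrt k$. In particular there are lattice simplices $P$ with $\eps(P)$ irrational.
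\end{corollary}

Lundman pointed out in \cite{Lun} that the general relationship between $s(L,x)$ and $\eps(X,L;x)$ is open. The first part of the next corollary shows that the equality seen in Theorem \ref{lundman} can fail for all multiples of $L$ at once. The second part should be compared with a theorem of Cutkosky and Kurano \cite{CK}: for a monomial space curve whose blown-up plane has a negative curve, the regularity of the symbolic powers is eventually a periodic linear function.

\begin{corollary}\label{cons}
\begin{enumerate}
\item There are a smooth projective toric variety $X$ and a nef and big line bundle $L$ on $X$ such that $\eps(X,L;1)$ is irrational. For these, $s(tL,1)<t\,\eps(X,L;1)$ for all $t\ge1$, and $t\mapsto s(tL,1)$ is not eventually a linear function plus a periodic one.
\item There is a monomial curve $t\mapsto(t^{a_0},\dots,t^{a_n})$, with ideal $\mathfrak p$ in $R=\C[x_0,\dots,x_n]$, $\deg x_i=a_i$, that has the following property. If $\rho(k)$ is the degree from which the Hilbert function of $R/\mathfrak p^{(k)}$ is constant, then $\lim\rho(k)/k$ is irrational.
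\end{enumerate}
\end{corollary}

Up to a bounded term, $\rho(k)$ is the Castelnuovo--Mumford regularity of $\mathfrak p^{(k)}$.

\begin{remark}
The toric varieties we construct have large dimension and are singular, and on a resolution the line bundle is only nef and big. We do not decide whether irrational values occur on toric surfaces, or for ample line bundles on smooth toric varieties.
\end{remark}

As in Mn\"ev's universality theorem \cite{Mnev} and its descendants \cite{Vak}, the proof encodes equations by small configurations. The difficulty here is that a polytope records only multiplicative relations between functions. We show that one particular simplex, built from fifth roots of unity, forces an \emph{additive} relation on every curve with small Seshadri quotient. Many copies of this simplex are then glued along multiplicative relations, so that every such curve maps to a Galois conjugate of $Z$. This is done in Section \ref{sec:univ}. Section \ref{sec:wps} passes to weighted projective spaces, and Section \ref{sec:irr} proves the corollaries.

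\section{Background}

We work over $\C$, and varieties are irreducible. The letter $B$ always denotes a smooth projective curve. For an effective $\Q$-divisor $D$ on $B$ and $f,f'\in\C(B)$, we write $f\equiv f'\bmod D$ if $\ord_b(f-f')$ is at least the coefficient of $D$ at every point $b$ of its support. The zero function satisfies every inequality $\dv f\ge\Delta$.

\subsection{Seshadri constants}
Let $A$ be an ample $\Q$-divisor on $Z$ and let $\Xi\subset Z$ be a finite set, with ideal sheaf $\mathfrak a$. For a non-constant morphism $\gamma:B\to Z$, let $\gamma^{-1}(\Xi)$ be the divisor defined by $\mathfrak a\cO_B$. If $\gamma$ is the normalisation of a curve, the degree of this divisor is the sum of the multiplicities of the curve at $\Xi$. Hence
\begin{equation}\label{sesh}
\eps(Z,A;\Xi)=\inf_{\gamma}\frac{\deg\gamma^*A}{\deg\gamma^{-1}(\Xi)},
\end{equation}
where $\gamma$ runs over the non-constant morphisms whose image meets $\Xi$. The quotient does not change when $B$ is replaced by a finite cover.

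Equivalently, $\eps(Z,A;\Xi)$ is the largest $t$ such that $A-tE$ is nef on the blow-up of $\mathfrak a$, where $E$ is the exceptional divisor. It is positive, and $A-tE$ is ample for $0<t<\eps(Z,A;\Xi)$; see \cite[Ch.~5]{Laz}. It is unchanged when $(Z,A,\Xi)$ is conjugated by a field automorphism of $\C$.

\subsection{Toric geometry}
Let $M$ be a lattice and $P\subset M_\R$ a full-dimensional rational polytope. It defines a toric variety $X_P$ with an ample $\Q$-divisor $L_P$ \cite{CLS}. We put $\eps(P)=\eps(X_P,L_P;1)$, so that $\eps(qP)=q\,\eps(P)$ for rational $q>0$.

A rational map from $B$ to the torus is a homomorphism $\Phi:M\to\C(B)^*$. We extend $\dv\circ\,\Phi$ linearly to $M_\R$.

\begin{definition}
For a non-trivial homomorphism $\Phi$, let $D_\Phi$ be the largest effective divisor such that $\Phi(u)\equiv1\bmod D_\Phi$ for all $u\in M$. Let $\Lambda_\Phi$ be the smallest $\Q$-divisor such that $\dv\Phi(p)\ge-\Lambda_\Phi$ for all $p\in P$. We call $\Phi$ a \emph{test curve} if $D_\Phi\ne0$. Its \emph{quotient} is $\deg\Lambda_\Phi/\deg D_\Phi$.
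\end{definition}

Under the morphism $B\to X_P$, the divisor $D_\Phi$ is the preimage of $1$ and $\Lambda_\Phi$ is the pull-back of $L_P$. Their supports are disjoint. By \eqref{sesh}, \emph{$\eps(P)$ is the infimum of the quotients of all test curves}.

\section{Universality of rational polytopes}\label{sec:univ}

In this section we prove Theorem \ref{main} with a general toric variety in place of a weighted projective space. We begin with the polytopes to be used and four lemmas.

Let $\Omega\supset\C$ be an algebraically closed field. Put $\zeta=e^{2\pi i/5}$, $\tau=(1+\sqrt5)/2$ and $\kappa_j=2-\zeta^j-\zeta^{-j}$ for $j\in\Z/5$. Then $\kappa_1=\kappa_4\neq0$ and $\kappa_2=\kappa_3=\tau^2\kappa_1$.

A \emph{golden triple} is a triple $(\sigma_0,\sigma_1,\sigma_2)$ in $\Omega^*$ with
\[
\sigma_2-\sigma_0=\tau^2(\sigma_1-\sigma_0).
\]
For each golden triple choose $y\in\Omega$ and define $x_j$, for $j\in\Z/5$, by
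\begin{equation}\label{ydef}
\kappa_1\sigma_0\,y(1-y)=\sigma_0-\sigma_1,\qquad x_j=1+(\zeta^j-1)y.
\end{equation}
We have $x_0=1$ and $x_jx_{-j}=1-\kappa_jy(1-y)$. Therefore
\begin{equation}\label{norms}
\sigma_1=\sigma_0x_1x_4,\qquad\sigma_2=\sigma_0x_2x_3,
\end{equation}
and in particular $x_j\neq0$. A Laurent monomial $\prod x_j^{k_j}$ is \emph{admissible} if $\sum jk_j\equiv0\pmod5$.

\begin{definition}\label{PS}
Let $S\subset\Omega\setminus\{-1\}$ be a finite set containing $0$. Let $M(S)\subset\Omega^*$ be the group generated by $1+S$ and by the admissible monomials of all golden triples in $1+S$. Suppose that $M(S)$ is non-trivial and torsion free, and write $[u]$ for the class of $u$ in $M(S)_\R$. Then $P(S)$ is the convex hull of the points
\[
[1+g]\quad(g\in S)\qquad\text{and}\qquad[\sigma_0]+\tfrac25[x_j^5]\quad(j\in\Z/5),
\]
the latter taken for all golden triples in $1+S$.
\end{definition}

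The polytope $P(S)$ is rational and contains $0$. It is full-dimensional, because every generator of $M(S)$ lies in the span of the listed points.

In the next three lemmas \emph{$\Phi$ is a test curve for $P(S)$ with quotient less than $4/3$}, and we put
\[
\phi(g)=\Phi(1+g)-1\qquad(g\in S).
\]

\begin{lemma}\label{golden}
For every golden triple in $1+S$ there is a root $\theta$ of $\theta^2=\theta+1$ such that
\[
\Phi(\sigma_2)-\Phi(\sigma_0)=\theta^2\bigl(\Phi(\sigma_1)-\Phi(\sigma_0)\bigr).
\]
If $\Phi(\sigma_1)=\Phi(\sigma_0)$, then $\Phi$ sends all admissible monomials of the triple to $1$.
\end{lemma}

\begin{proof}
After a finite cover of $B$ we may write $\Phi(x_1^5)=X_1^5$ with $X_1\in\C(B)$. Put $X_j=X_1^j\,\Phi(x_jx_1^{-j})$ for $0\le j\le 4$. Then $X_0=1$, and $\Phi(\prod x_j^{k_j})=\prod X_j^{k_j}$ for every admissible monomial.

Write $D=D_\Phi$. Since $X_1^5\equiv1\bmod D$, there is a decomposition $D=\sum_{i\in\Z/5}D_i$ into effective divisors with disjoint supports such that $X_1\equiv\zeta^i\bmod D_i$. It follows that $X_j\equiv\zeta^{ij}\bmod D_i$. Consider the Fourier transform
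\[
Y_i=\frac15\sum_j\zeta^{-ij}X_j,\qquad\text{so that}\qquad X_j=\sum_i\zeta^{ij}Y_i.
\]
Then $Y_i\equiv0\bmod D-D_i$.

Let $\Delta=\frac12(\Lambda_\Phi+\dv\Phi(\sigma_0))$. Its support is disjoint from that of $D$, and its degree is $\frac12\deg\Lambda_\Phi<\frac23\deg D$. As $[\sigma_0]+\frac25[x_j^5]\in P(S)$, we have $\dv X_j\ge-\Delta$ for all $j$. Hence $\dv Y_i\ge D-D_i-\Delta$. If $Y_i\neq0$, taking degrees gives
\[
\deg D_i\ge\deg D-\deg\Delta>\tfrac13\deg D.
\]
So at most two of the $Y_i$ are non-zero.

Thus $X_j=\zeta^{ij}Y+\zeta^{i'j}Y'$ for some $i\ne i'$ and some functions with $Y+Y'=1$. This gives $X_jX_{-j}=1-\kappa_{j(i-i')}YY'$, and by \eqref{norms}
\[
\Phi(\sigma_j)-\Phi(\sigma_0)=-\kappa_{j(i-i')}\,\Phi(\sigma_0)\,YY'\qquad(j=1,2).
\]
The ratio $\kappa_{2(i-i')}/\kappa_{i-i'}$ is $\tau^2$ or $\tau^{-2}$, which proves the first assertion. If $\Phi(\sigma_1)=\Phi(\sigma_0)$ then $YY'=0$. In that case $X_j=\zeta^{ij}$ for all $j$, or $X_j=\zeta^{i'j}$ for all $j$, and the second assertion follows.
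\end{proof}

The root $\theta$ may vary from triple to triple. Five triples suffice to remove this ambiguity. Let $T=\{-1,0,1,\tau^{-1},\tau\}$.

\begin{lemma}\label{midpoint}
If $g+Th\subset S$, then $\phi(g+h)+\phi(g-h)=2\phi(g)$. If moreover $\phi(g+h)=\phi(g)$, then $\phi$ is constant on $g+Th$.
\end{lemma}

\begin{proof}
Let $a,b,p,q$ be the values of $\phi(g+th)-\phi(g)$ at $t=\tau^{-1},\tau,1,-1$ respectively. The elements $1+g+th$ form a golden triple when $t$ runs through any one of
\[
(0,\tau^{-1},\tau),\quad(1,\tau^{-1},0),\quad(\tau,1,0),\quad(\tau^{-1},0,-1),\quad(-1,0,\tau).
\]
Apply Lemma \ref{golden} to these five triples, with roots $\theta_0,\dots,\theta_4$. Using $\theta_i^2-1=\theta_i$, we obtain
\[
b=\theta_0^2a,\qquad p=\theta_1a,\qquad b=\theta_2p,\qquad q=-\theta_3a,\qquad b=-\theta_4q.
\]
If $a=0$ or $p=0$, then all four values vanish. Otherwise $\theta_1\theta_2=\theta_0^2=\theta_3\theta_4$. The product of the two distinct roots is $-1$, and the squares of the two roots are distinct and positive. So all the $\theta_i$ are equal, and $p+q=0$.
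\end{proof}

\begin{lemma}\label{scaling}
For every finite set $C\subset\Q$ there is a finite set $\widehat C\subset\R$, containing $C\cup\{0,1\}$ and depending only on $C$, with the following property. If $\widehat Cg\subset S$, then $\phi(cg)=c\,\phi(g)$ for all $c\in C$. If in addition $\phi(g)=0$, then $\phi$ vanishes on $\widehat Cg$.
\end{lemma}

\begin{proof}
Choose a positive integer $N$ with $C\subset\frac1N\Z\cap[-N,N]$. Let $\widehat C$ consist of the numbers $(k+t)/N$ with $k\in\Z$, $|k|\le N^2$ and $t\in T$. By Lemma \ref{midpoint} the values $\phi(kg/N)$ form an arithmetic progression, and $\phi(0)=0$. Both assertions now follow from that lemma.
\end{proof}

The last lemma is a statement about polynomial interpolation. It will turn the homogeneity given by Lemma \ref{scaling} into linearity.

Let $R_1,R_2,\dots$ be $\Q$-subspaces of $\Omega$. Let $U\subset\Omega$ be a $\Q$-subspace with a basis $w_1,\dots,w_r$ such that
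\[
w_i\in R_{d_i}\cap R_{d_i+1},\qquad1\le d_1\le\dots\le d_r.
\]

\begin{definition}
An \emph{arc of degree $n$} is a polynomial $u(c)=\sum_{i=1}^nc^iu_i$ with $u_i\in R_i\cap U$. The degree is part of the data, and $u_n$ may vanish. A \emph{frame} is a finite set of pairs $(u,C_u)$, where $u$ is an arc and $C_u\subset\Q^*$ is a finite set with more than $\deg u$ elements. Its \emph{set of values} is $\Sigma=\{u(c):c\in C_u\}$, the union being over all pairs.

Let $K$ be a field of characteristic zero. A function $\psi:\Sigma\to K$ is \emph{adapted} if, for each pair $(u,C_u)$, the function $c\mapsto\psi(u(c))$ on $C_u$ is given by a polynomial of degree at most $\deg u$ without constant term.
\end{definition}

\begin{lemma}\label{interp}
Let $\Sigma_0\subset U$ be finite. Every frame is contained in a frame whose set of values contains $\Sigma_0$, and for which every adapted function is the restriction of a $\Q$-linear map $U\to K$.
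\end{lemma}

\begin{proof}
We may assume that $\Sigma_0$ contains the values of the given frame. For $1\le j\le r$ define $\Theta_j:(\Q^*)^{2j+1}\to U$ by
\[
\Theta_j(c_{-j},\dots,c_j)=\sum_{i=1}^j(c_i+c_{-i})\,\Pi^{d_i}\,w_i,\qquad\Pi=\prod_{l=-j}^jc_l.
\]
The image of $\Theta_j$ is the span of $w_1,\dots,w_j$, since $c_0$ can be chosen so that $\Pi=1$. As a function of $c_0$, the map $\Theta_j$ is an arc of degree $d_j$. As a function of any other variable it is an arc of degree $d_j+1$.

Let $C\subset\Q^*$ be a finite set with more than $d_r+1$ elements such that $\Sigma_0\subset\Theta_r(C^{2r+1})$. Add to the frame all pairs $(u,C)$, where $u$ arises from some $\Theta_j$ by giving all variables but one a value in $C$. The new set of values is $\Sigma=\bigcup_j\Theta_j(C^{2j+1})$.

Let $\psi$ be adapted. By interpolation in one variable at a time, $\psi\circ\Theta_j$ agrees on $C^{2j+1}$ with a polynomial $G_j$ over $K$ of degree at most $d_j+1$ in each variable. Moreover $G_j$ is divisible by $c_0$ and has degree at most $d_j$ in $c_0$. Consider the conditions
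\[
G_j(c)=G_{j'}(c')\quad\text{whenever}\quad\Theta_j(c)=\Theta_{j'}(c').
\]
They are linear equations over $\Q$ in the coefficients of the $G_j$. The number of these coefficients does not depend on $C$, so a fixed finite subset of the equations implies all of them. The equations in which all coordinates of $c$ and $c'$ lie in $C$ do hold. Hence, if $C$ has been chosen large enough, they all hold. There is then a function $F:U\to K$, extending $\psi$, with $F\circ\Theta_j=G_j$ for all $j$.

Substituting for $c_0$ so that $\Pi=1$, we see that $F\bigl(\sum_{i=1}^r(c_i+c_{-i})w_i\bigr)$ is a Laurent polynomial in the variables $c_{\pm i}$. It is annihilated by each $\partial/\partial c_i-\partial/\partial c_{-i}$. By considering the lowest power of a variable, we see that no negative power can occur. So it is a polynomial in the sums $c_i+c_{-i}$. In other words, $F(\sum t_iw_i)$ is a polynomial in $t_1,\dots,t_r$. It has no constant term, because $c_0$ divides $G_r$.

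Let $t^\alpha$ be a monomial occurring in $F$, and let $j$ be the largest index with $\alpha_j>0$. The polynomials $(c_i+c_{-i})(\Pi/c_0)^{d_i}$, for $i\le j$, are algebraically independent. Hence $G_j=F\circ\Theta_j$ has degree at least $\sum\alpha_id_i$ in $c_0$. So $\sum\alpha_id_i\le d_j$, which forces $t^\alpha=t_j$. Thus $F$ is linear.
\end{proof}

\begin{theorem}\label{polytope}
Let $Z\subset\PP^N$ be a variety of positive dimension, defined over $\Qb$ and containing the point $o=(1:0:\dots:0)$. Put $\eps=\eps(Z,\cO(1);o)$, and let $d$ be a positive integer with $\frac{d+1}d\eps\le\frac43$. Then there is a rational polytope $P$ with $\eps(P)=\frac{d+1}d\eps$.
\end{theorem}

\begin{proof}
Let $f_1,\dots,f_N\in\C(Z)$ be the affine coordinates centred at $o$, and let $\Omega$ be an algebraic closure of $\C(Z)$. Let $I$ be the ideal of polynomial relations \emph{with rational coefficients} among the $f_i$. Its zero set in $\C^N$ is the union of the affine parts of the Galois conjugates of $Z$. Choose $e\ge1$ such that $I$ is generated by polynomials of degree at most $e$. These have no constant term.

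For $i\ge1$ let $R_i$ be the $\Q$-span of the monomials $f^\alpha$ with
\[
d|\alpha|\le i\le(d+1)|\alpha|.
\]
Let $U$ be the $\Q$-span of the $f^\alpha$ with $1\le|\alpha|\le e$. Each of these lies in $R_{d|\alpha|}\cap R_{d|\alpha|+1}$, so Lemma \ref{interp} applies to $U$. Fix a frame as in that lemma such that:
\begin{itemize}
\item it contains the arcs $c^df_i$ of degree $d$ and $c^{d+1}f_i$ of degree $d+1$, for all $i$;
\item its set of values $\Sigma$ contains $f^\alpha$ for $1\le|\alpha|\le e$, and $f^\alpha+f_i+f^\alpha f_i$ for $1\le|\alpha|<e$ and all $i$.
\end{itemize}
For each arc $u$ of the frame, factor
\begin{equation}\label{factor}
1+u(c)=\prod_{l=1}^{\deg u}(1+c\,g_{u,l}),\qquad g_{u,l}\in\Omega.
\end{equation}
Thus $u_i$ is the $i$-th elementary symmetric function of the $g_{u,l}$. Let $C$ be the union of the sets $C_u$, and put
\[
S=\bigcup_{u,l}\widehat C\,g_{u,l}.
\]

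We check that Definition \ref{PS} applies. Let $\mathcal R$ be the integral closure of the local ring $\cO_{Z,o}$ in $\Omega$. The $u_i$ vanish at $o$, so every $g\in S$ lies in all maximal ideals of $\mathcal R$. Hence $1+g$ is a unit of $\mathcal R$. By \eqref{ydef} and \eqref{norms}, each $y$ lies in $\mathcal R$ and each $x_j$ is a unit. Modulo a maximal ideal $\mathfrak n$ we have $y\equiv0$ or $y\equiv1$, so either all $x_j\equiv1$ or all $x_j\equiv\zeta^j$. Therefore $M(S)\subset1+\mathfrak n$, and $M(S)$ is torsion free. By \eqref{factor} it contains $1+\Sigma$, so it is non-trivial. We take $P=P(S)$.

\begin{claim}\label{upper}
$\eps(P)\le\frac{d+1}d\eps$.
\end{claim}

\begin{proof}[Proof of Claim \ref{upper}]
Let $\gamma:B\to Z$ be a non-constant morphism whose image contains $o$. As $\mathcal R$ is integral over $\cO_{Z,o}$, the map $\gamma^*:\cO_{Z,o}\to\C(B)$ extends to a ring homomorphism $a\mapsto\bar a$ from $\mathcal R$ to an algebraic closure of $\C(B)$. After a finite cover of $B$, the images of all $g\in S$ and of all the elements $y$ lie in $\C(B)$. By restriction we get $\Phi:M(S)\to\C(B)^*$. It is non-trivial, since $\Phi(1+f_i)=1+\gamma^*f_i$.

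Let $H$ be the hyperplane at infinity, and put
\[
\Lambda=\tfrac1d\gamma^*H,\qquad D=\tfrac1{d+1}\gamma^{-1}(o).
\]
These effective $\Q$-divisors have disjoint supports, and $\dv\bar f_i\ge(d+1)D-d\Lambda$. By the definition of $R_i$, every $w\in R_i$ satisfies $\dv\bar w\ge i(D-\Lambda)$. The Newton polygon of \eqref{factor} at each point of $B$ then gives $\dv\bar g\ge D-\Lambda$ for all $g\in S$. In particular $\dv(1+\bar g)\ge-\Lambda$ and $1+\bar g\equiv1\bmod D$.

For a golden triple in $1+S$, equation \eqref{ydef} now gives
\[
\dv\bigl(\bar\sigma_0\,\bar y(1-\bar y)\bigr)\ge D-\Lambda.
\]
This implies $\dv(\bar\sigma_0\bar x_j^2)\ge-\Lambda$: at a pole of $\bar y$ use the displayed inequality, and elsewhere use $\dv\bar\sigma_0\ge-\Lambda$. It also implies that at each point of $D$ we have $\bar y\equiv0$ or $\bar y\equiv1$ modulo $D$. So all admissible monomials are congruent to $1$ modulo $D$.

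We have shown that $\Lambda_\Phi\le\Lambda$ and $D_\Phi\ge D$. The quotient of $\Phi$ is therefore at most $\frac{d+1}d$ times the quotient of $\gamma$ in \eqref{sesh}.
\end{proof}

\begin{claim}\label{lower}
Every test curve $\Phi$ for $P$ with quotient less than $4/3$ has quotient at least $\frac{d+1}d\eps$.
\end{claim}

\begin{proof}[Proof of Claim \ref{lower}]
Define $\psi:\Sigma\to\C(B)$ by $\psi(w)=\Phi(1+w)-1$. By \eqref{factor} and Lemma \ref{scaling},
\[
1+\psi(u(c))=\prod_l\bigl(1+c\,\phi(g_{u,l})\bigr)\qquad(c\in C_u).
\]
So $\psi$ is adapted, and it extends to a $\Q$-linear map $\psi:U\to\C(B)$. Since $C_u$ has more than $\deg u$ elements, we obtain an identity of polynomials in $c$:
\begin{equation}\label{coeffs}
1+\sum_ic^i\psi(u_i)=\prod_l\bigl(1+c\,\phi(g_{u,l})\bigr).
\end{equation}

Put $h_i=\psi(f_i)$. For $1\le|\alpha|<e$, apply $\Phi$ to the identity
\[
(1+f^\alpha)(1+f_i)=1+(f^\alpha+f_i+f^\alpha f_i).
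\]
Together with the linearity of $\psi$, this gives $\psi(f^\alpha f_i)=\psi(f^\alpha)h_i$. Hence $\psi(f^\alpha)=h^\alpha$ for $1\le|\alpha|\le e$. By linearity again, the chosen generators of $I$ vanish at $(h_1,\dots,h_N)$. So
\[
\gamma=(1:h_1:\dots:h_N)
\]
maps $B$ into a Galois conjugate $Z'$ of $Z$.

The $h_i$ are not all zero. If they were, then $\psi=0$, and \eqref{coeffs} would give $\phi(g_{u,l})=0$ for all $u$ and $l$. By Lemma \ref{scaling}, $\phi$ would vanish on $S$. By Lemma \ref{golden}, $\Phi$ would then be trivial on all generators of $M(S)$, which is not the case.

Since $0$ and $[1+g]$ lie in $P$, we have $\dv\phi(g)\ge D_\Phi-\Lambda_\Phi$ for all $g\in S$. Apply \eqref{coeffs} to the arcs $c^df_i$ and $c^{d+1}f_i$. It shows that $h_i$ is a product of $d$ functions of the form $\phi(g)$, and also a product of $d+1$ such functions. The first expression bounds the poles of $h_i$ and the second its zeros:
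\[
\dv h_i\ge(d+1)D_\Phi-d\Lambda_\Phi.
\]
Thus $\gamma$ is non-constant, $\deg\gamma^*\cO(1)\le d\deg\Lambda_\Phi$, and $\gamma^{-1}(o)\ge(d+1)D_\Phi$. Therefore
\[
\eps=\eps(Z',\cO(1);o)\le\frac{d\deg\Lambda_\Phi}{(d+1)\deg D_\Phi}.\qedhere
\]
\end{proof}

As $\frac{d+1}d\eps\le\frac43$, the two claims prove the theorem.
\end{proof}

\section{Weighted projective spaces}\label{sec:wps}

We now replace an arbitrary polytope by the simplex of a weighted projective space. The simplex will project onto the polytope with large fibres. That such a projection preserves the Seshadri constant is a case of Ito's estimate \cite[Thm.~3.6]{Ito14}; we include the short argument.

\begin{prop}\label{wps}
For every full-dimensional rational polytope $P\subset\R^n$ there is a polarized weighted projective space $(X,L)$ such that $\eps(X,L;1)$ is a positive rational multiple of $\eps(P)$.
\end{prop}

\begin{proof}
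After a dilation, $P$ is a lattice polytope whose lattice points $p_1,\dots,p_r$ affinely generate $\Z^n$. Choose distinct primes $q_1,\dots,q_r$ with $\eta:=\sum1/q_i<1/\eps(P)$. Put
\[
v_i=(p_i,1)/q_i,\qquad\Gamma=\sum\Z v_i\supset\Z^{n+1},
\]
and let $h$ be the last coordinate. If $\sum k_i/q_i=0$ with $k_i\in\Z$, then $q_i$ divides $k_i$ for each $i$. Hence $\Gamma\cap\ker h=\Z^n$.

Let $V$ be the finite set of non-zero points of $\Gamma$ in the zonotope $\sum[0,1]v_i$. Then $0<h(v)\le\eta$ for $v\in V$. Let $\pi:\Z^V\to\Gamma$ send the basis vector $e_v$ to $v$, and put
\[
\widetilde M=\ker(h\circ\pi),\qquad\widetilde P=\{x\in\R_{\ge0}^V:h(\pi(x))=1\}.
\]
With respect to the lattice $\widetilde M$, and up to translation, $\widetilde P$ is the polytope of $\cO(q)$ on the weighted projective space with weights $qh(v)$, where $q=\prod q_i$. Moreover $\pi(\widetilde M)=\Z^n$ and $\pi(\widetilde P)=P\times\{1\}$. It suffices to show that $\eps(\widetilde P)=\eps(P)$.

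We first show that $\ker\pi$ is generated by the vectors
\[
\rho=e_v+e_{v_i}-e_{v+v_i},\qquad v,\ v+v_i\in V.
\]
Work modulo these vectors, and put $e_0=0$. Call $k\in\Z^r$ \emph{good} if $v(k)=\sum k_iv_i$ lies in the zonotope. We assert that
\begin{equation}\label{good}
e_{v(k)}\equiv\sum k_ie_{v_i}\qquad\text{for every good }k.
\end{equation}
If two good vectors differ by a unit vector, then \eqref{good} holds for both or for neither. A good $k$ lies in $[0,1]^r+\xi$ for some $\xi\in\R^r$ with $\sum\xi_iv_i=0$. For $0\le t\le1$, the integer points of the cube $[0,1]^r+t\xi$ are good, and they form a non-empty set that is connected by unit steps. For $t'$ near $t$, the integer points of the cube at $t'$ are among those of the cube at $t$. Since \eqref{good} holds for $k=0$, it holds throughout the path, and so for the given $k$.

By \eqref{good}, any element of $\ker\pi$ is congruent to some $\sum k_ie_{v_i}$ with $v(k)=0$. Such a $k$ is good, so this sum is congruent to $0$. This proves that the $\rho$ generate $\ker\pi$.

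For each such $\rho$, the vector $\rho/h(v+v_i)$ is a difference of two points of $\widetilde P$. If a test curve $\Phi$ for $\widetilde P$ has $\Phi(\rho)\ne1$, then
\[
\deg D_\Phi\le\deg\Phi(\rho)\le\eta\deg\Lambda_\Phi,
\]
where the middle term is the degree of the function $\Phi(\rho)$. The quotient of $\Phi$ is then at least $1/\eta>\eps(P)$. The remaining test curves factor through $\Z^n$. They are exactly the test curves for $P$, with the same quotients.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Put $\eps_0=\eps(Z,A;\Xi)$, and choose positive integers $l,k$ with $1<l\eps_0/k<4/3$. Then $lA-kE$ is ample on the blow-up of the ideal $\mathfrak a$ of $\Xi$. After multiplying $l$ and $k$ by a large integer, it is generated by sections $s_1,\dots,s_N\in H^0(Z,A^{\otimes l}\otimes\mathfrak a^k)$, and there is a section $s_0\in H^0(Z,A^{\otimes l})$ that vanishes at no point of $\Xi$. All these sections can be taken over $\Qb$.

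The morphism $f=(s_0:\dots:s_N):Z\to\PP^N$ is finite. For every non-constant $\gamma:B\to Z$ we have $(f\gamma)^{-1}(o)=k\,\gamma^{-1}(\Xi)$. Every curve in $f(Z)$ lifts to $Z$ after a finite cover, so \eqref{sesh} gives
\[
\eps(f(Z),\cO(1);o)=l\eps_0/k<4/3.
\]
Now apply Theorem \ref{polytope} to $f(Z)$, with $d$ large, and then Proposition \ref{wps}.
\end{proof}

\section{Irrational Seshadri constants}\label{sec:irr}

To deduce Corollary \ref{irr} we need input defined over $\Qb$, so the examples of \cite{LU,MMSZ,Rol} cannot be quoted. We adapt the first step of their source \cite{LU}. The iteration of de Jonqui\`eres transformations used below is due to Dionne and Roth \cite{DR}, and the use of a cyclic group to make it explicit is due to Laface and Ugaglia \cite{LU}.

Fix $m\ge5$ and put $n=2m$. Let the $m$-th roots of unity act on $\PP^1\times\PP^1$ by $(x,y)\mapsto(\omega x,\omega^{-1}y)$. For $a\in\Q^*$ let $\nu(a)=\log_2|a|_2$, where $|\cdot|_2$ is the $2$-adic absolute value. The \emph{increments} of a quadruple $(a_1,\dots,a_4)$ in $\Q^*$ are the three numbers $\nu(a_{i+1})-\nu(a_i)$.

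Consider four points $(x_i,y_i)\in(\Q^*)^2$. Let $\xi_1,\xi_2,\xi_3$ be the increments of $(x_i)$, and $\eta_1,\eta_2,\eta_3$ those of $(y_i)$. We call the four points \emph{expanding} if
\[
\xi_2=\eta_2=1,\qquad1\le\eta_1\le\xi_1,\qquad1\le\eta_3\le\xi_3.
\]
In that case let $Y$ be the blow-up of their four orbits, which consist of $2n$ points. Let $E$ be the sum of the exceptional curves, and let $F_1$ and $F_0$ be the fibre classes of $x$ and $y$. The canonical class is $K=E-2F_0-2F_1$.

\begin{lemma}\label{iterate}
The surface $Y$ is also the blow-up of the orbits of another expanding quadruple. For this second description, the pair of fibre classes $(F_1,F_0)$ is replaced by $(F_2,F_1)$, where $F_2=(n-2)F_1-F_0-K$.
\end{lemma}

\begin{proof}
Put $X=x^m$, $X_i=x_i^m$, $u_i=x_iy_i$ and $w_i=\prod_{j\ne i}(X_i-X_j)^{-1}$. The increments of $(X_i)$ are $m\xi_1,m,m\xi_3$, and those of $(w_i)$ are $0,-m,-2m\xi_3$.

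Let $(r_i)$ be either $(u_i)$ or $(X_i/u_i)$. Its increments lie strictly between $0$ and those of $(X_i)$. Hence the term $i=2$ strictly dominates $\sum w_ir_i$ in absolute value, and the term $i=3$ strictly dominates $\sum w_ir_iX_i$. The quotient $\sum w_ir_iX_i/\sum w_ir_i$ therefore has $\nu$-value $\nu(X_2)+\nu(r_3)-\nu(r_2)$. Call this quotient $\beta$ for $r_i=u_i$, and $\delta$ for $r_i=X_i/u_i$. Then
\begin{equation}\label{betadelta}
\nu(\beta)=\nu(X_2)+2,\qquad\nu(\delta)=\nu(X_2)+m-2,
\end{equation}
and both values lie strictly between $\nu(X_2)$ and $\nu(X_3)$.

Four values $a_i$ at the nodes $X_i$ are interpolated by a polynomial of degree at most $2$ exactly when $\sum w_ia_i=0$. So there are such polynomials $Q,Q'$ with
\[
Q(X_i)=u_i(X_i-\beta),\qquad Q'(X_i)=(X_i/u_i)(X_i-\delta).
\]
The forms
\[
s_0=Q(X)-x(X-\beta)\,y,\qquad s_1=-x^{m-1}(X-\delta)+Q'(X)\,y
\]
have bidegree $(n,1)$ and vanish on the four orbits. As linear forms in $y$, their determinant is $QQ'-X(X-\beta)(X-\delta)$.

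This determinant is not zero. Otherwise $Q$ would divide $X(X-\beta)(X-\delta)$, and by \eqref{betadelta} the first increment of $(Q(X_i))$ would be $0$ or $m\xi_1$. But that increment is $\xi_1+\eta_1$. So the determinant is a non-zero multiple of $\prod(X-X_i)$. As a binary form of degree $2n$ in $x$, it has $2n$ simple zeros.

It follows that $(x,y)\mapsto(x,s_1/s_0)$ is the composite of the elementary transformations at the $2n$ points (compare \cite[\S1.1]{LU}). It is equivariant, and it identifies $Y$ with the blow-up of the images of the fibres through those points. These images are the orbits of the points $(x_i,y_i')$, where
\[
y_i'=-\frac{x_i^{m-2}}{y_i}\cdot\frac{X_i-\delta}{X_i-\beta}.
\]
The fibre class of $s_1/s_0$ is $nF_1+F_0-E=F_2$. By \eqref{betadelta}, the increments of $(y_i')$ are
\[
(m-2)\xi_1-\eta_1,\qquad(m-3)-(m-4)=1,\qquad(m-2)\xi_3-\eta_3.
\]
Hence the quadruple $(y_i',x_i)$ is expanding.
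\end{proof}

\begin{lemma}\label{node}
There are a normal projective surface $Z$ over $\Qb$, an ample $\Q$-divisor $A$ on $Z$ and a node $z\in Z$ such that $\eps(Z,A;z)=\sqrt{m/(m-2)}$.
\end{lemma}

\begin{proof}
Take $y_i=2^{-i}$ for $i=1,\dots,4$, and let $(x_i,y_i)$ be the corresponding points of the invariant curve
\[
x=y^{m-1}\,\frac{y^m-2^{1-3m}}{y^m-2^{-1-2m}}.
\]
The increments of $(y_i)$ are $1,1,1$ and those of $(x_i)$ are $m-1,1,m-1$. So the quadruple is expanding. The strict transform $C\subset Y$ of the curve is smooth and rational, of class $F_1+(n-1)F_0-E$, and $C^2=-2$.

Repeated use of Lemma \ref{iterate} gives nef classes $F_j$, for $j\ge0$, with $F_j^2=0$ and $F_{j+1}=(n-2)F_j-F_{j-1}-K$. The classes $G_j=F_j-K/(n-4)$ are orthogonal to $K$ and satisfy
\[
G_{j+1}=(n-2)G_j-G_{j-1}.
\]
Let $\lambda>1$ be given by $\lambda+\lambda^{-1}=n-2$. Then $\lambda^{-j}F_j$ converges to a positive multiple of $G_1-\lambda^{-1}G_0$. This class is therefore nef and has square zero.

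We have $C=(n-3)G_0-G_1$, $G_0\cdot C=1$ and $G_0^2=2/(n-4)$. So the rational class $L=2G_0+C$ satisfies $L\cdot C=0$ and $L^2=2n/(n-4)$. Furthermore
\[
G_1-\lambda^{-1}G_0=\tfrac12(n-3-\lambda^{-1})(L-C)-C
\]
is a positive multiple of $L-tC$ for some $t>0$. As its square is zero, $2t^2=L^2$, that is, $t=\sqrt{m/(m-2)}$.

Next we show that $L\cdot\Gamma>0$ for every irreducible curve $\Gamma\ne C$. Since $L=(L-tC)+tC$, the only alternative is $L\cdot\Gamma=C\cdot\Gamma=0$. Then $\Gamma$ is orthogonal to $G_0$ and $G_1$, so that
\[
F_0\cdot\Gamma=F_1\cdot\Gamma=K\cdot\Gamma/(n-4).
\]
In particular $\Gamma$ is not a component of $E$, and the common value is positive.

Let $\Gamma'$ be the union of the translates of $\Gamma$ under the group. It is the strict transform of an invariant reduced curve of some bidegree $(e,e)$, with at most $e$ components. Let $\mu_1,\dots,\mu_4$ be its multiplicities at the four orbits. The equation $K\cdot\Gamma'=(n-4)e$ says that $\sum\mu_i=2e$. Adjunction gives $\Gamma'\cdot(\Gamma'+K)\ge-2e$, which reads
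\[
m\sum\mu_i^2\le2e^2+(2m-2)e.
\]
Since $\sum\mu_i^2\ge e^2$ and $m\ge5$, this forces $e\le2$. For $e=1,2$ it also forces all $\mu_i\le1$. So the curve contains $2e$ of the four orbits. But for $e\le2$ and $m\ge5$, a semi-invariant form of bidegree $(e,e)$ is a monomial times a polynomial of degree at most $e$ in $xy$. The four values $x_iy_i$ are distinct and non-zero, so we have a contradiction.

By Artin's criterion \cite{Art}, $C$ contracts to a node $z$ on a normal projective surface $Z$, and $Y$ is the blow-up of $z$ with exceptional divisor $C$. The class $L$ descends to a $\Q$-divisor $A$, which is ample by the Nakai--Moishezon criterion. The class $L-tC$ is nef, and $L-t'C$ has negative square for $t'>t$. Hence $\eps(Z,A;z)=t$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{irr}]
If $k$ is a square, take projective space. Otherwise, choose a solution of Pell's equation $a^2-kb^2=1$ in positive integers with $a\ge4$, and put $m=a+1$. Then $m(m-2)=kb^2$, so
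\[
\sqrt{m/(m-2)}=\frac{b}{m-2}\sqrt k.
\]
Apply Theorem \ref{main} to the surface of Lemma \ref{node} and a Cartier multiple of $A$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cons}]
Let $X=\PP(a_0,\dots,a_n)$, with $\gcd(a_i)=1$, and $L=\cO(q)$ be such that $\eps=\eps(X,L;1)$ is irrational.

(1) A projective toric resolution of $X$ is an isomorphism over the torus. Pulling back $L$ changes neither $\eps$ nor the numbers $s(tL,1)$. The inequality in \eqref{jets} is strict because $\eps$ is irrational. An integer-valued function that is eventually linear plus periodic has rational slope, so the second assertion also follows from \eqref{jets}.

(2) By the Zariski--Nagata theorem, a weighted form lies in $\mathfrak p^{(k)}$ exactly when it vanishes to order at least $k$ at $1\in X$. So the Hilbert function of $R/\mathfrak p^{(k)}$ in degree $j$ is the rank of the map sending the forms of degree $j$ to their $(k-1)$-jets at $1$. Thus $\rho(k)$ is the degree from which this map is surjective. Multiplication by monomials shows that surjectivity in degree $j$ implies surjectivity in all degrees at least $j+c$, where $c$ is the conductor of the semigroup generated by the $a_i$. Hence $\rho(k)$ differs by a bounded amount from
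\[
q\cdot\min\{t:s(tL,1)\ge k-1\}.
\]
By \eqref{jets}, $\rho(k)/k$ tends to $q/\eps$, which is irrational.
\end{proof}

\end{document}
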